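\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4,parskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Hilbert's tenth problem in three unknowns\\ over polynomial rings of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a polynomial equation in three unknowns has a solution in $\F_q[t]$. The same holds over $R[t]$ for every integral domain $R$ of positive characteristic. In fact, every recursively enumerable set is represented by the integral points on a one-parameter family of affine surfaces.
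\end{abstract}

\section{Introduction}

Our subject is the number of unknowns needed to make Diophantine equations undecidable. An equation in two unknowns defines a curve, and for curves one expects a decision procedure. The first case where undecidability is plausible is thus that of three unknowns, or of surfaces. Baker, Matiyasevich and Robinson believed that over $\N$ the problem is already undecidable at this point (see \cite{MR} and the introduction of \cite{Sun}).

We consider the corresponding question for $\F_q[t]$, the function field counterpart of $\Z$. Denef proved that Hilbert's tenth problem over $R[t]$ is undecidable for every integral domain $R$ of positive characteristic \cite{Denef}. We show that three unknowns suffice for all these rings.

\begin{Theorem}\label{thm}
Let $R$ be an integral domain of characteristic $p>0$. There is no algorithm which decides whether a given polynomial in three unknowns with coefficients in $\F_p[t]$ has a zero in $R[t]^3$.
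\end{Theorem}

The proof simulates a Turing machine directly and makes no use of undecidability over $\Z$. Our surfaces are fibred over a twisted Fermat curve, whose integral points select the length of a circular tape. The integral points on a fibre are linear combinations of cyclic binary words. The main work is to single out computations among them by congruences alone, since a congruence does not raise the dimension.

The construction is uniform in the input of the machine. It therefore gives a more precise statement, in which the degree in the unknowns is fixed:

\begin{Theorem}\label{thm2}
Let $p$ be a prime and $S\subset\N$ a recursively enumerable set. There are a power $B$ of $p$ and a polynomial $F\in\F_p[t][a,U,W,Z]$ such that for every integral domain $R$ of characteristic $p$ and every $j\in\N$,
\[
j\in S\iff F(t^{B^j},U,W,Z)=0\ \text{ has a solution }U,W,Z\in R[t].
\]
\end{Theorem}

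Theorem \ref{thm} follows by taking $S$ non-recursive. Sections \ref{s:TM} and \ref{s:ML} contain the combinatorial part of the proof. The two curves are treated in Section \ref{s:curves}, and $F$ is written down in Section \ref{s:eq}.

\section{Diophantine equations with few unknowns}

We briefly survey earlier results and the origin of the tools used below.

Soon after the negative solution of Hilbert's tenth problem, Matiyasevich and Robinson reduced the number of unknowns over $\N$ to thirteen \cite{MR}. One of their devices is to merge several algebraic conditions and a divisibility into one equation with a single extra unknown. We use a simple instance of this in Section \ref{s:eq}. Matiyasevich then reached nine unknowns, with a full proof given by Jones \cite{Jones}. Over $\Z$, Sun obtained eleven \cite{Sun}. This has recently been lowered to five by Sun and Xie, as reported in \cite{Sun2}.

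In positive characteristic, Denef's theorem was strengthened by Demeyer, who showed that all recursively enumerable subsets of $\F_q[t]$ are Diophantine \cite{Demeyer}. Undecidability over $\F_q(t)$ is due to Pheidas for odd $q$ and to Videla for even $q$ \cite{Pheidas}, \cite{Videla}. For recent work on function fields, see \cite{Daans}, \cite{PV}. The usual route to undecidability in this setting is to interpret an undecidable structure on the integers, which takes new unknowns for each arithmetic operation. We have not found a result for three unknowns in the literature.

Two phenomena of characteristic $p$ will replace such an interpretation. First, an isotrivial curve may carry an infinite Frobenius orbit of points. The idea of using this to define $\{t^{p^n}\}$ goes back to \cite{Denef} and \cite{Pheidas}. Secondly, curves that change genus have finitely many rational points, but Abramovich and Voloch showed that this number can be unbounded in a family \cite{AV}. Our fibres are curves of this kind.

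We also use three familiar combinatorial facts: Post's observation that the steps of a deterministic machine may be made symmetric \cite{Post}, the uniqueness of Zeckendorf-type expansions, and the three-term relation between the invariants of four points on a line. The last of these is also used to encode a bit in quantum information theory \cite{ZR}. Proofs of what we need are included.

\section{Turing machines}\label{s:TM}

Fix a recursively enumerable set $S\subset\N=\{0,1,2,\dots\}$. We first express membership in $S$ through local changes of single bits.

A \emph{register} is a string of $\kappa$ bits, ordered as a binary number. An \emph{array} is a cyclic sequence $\omega=(\omega_i)_{i\in\Z/2m}$ of registers. Arrays are ordered lexicographically, from the most significant register $\omega_{2m-1}$ down to $\omega_0$. A \emph{move} consists of two ordered pairs of registers which differ in exactly one of their $2\kappa$ bits. It allows us to replace either pair by the other in any position $(\omega_i,\omega_{i+1})$.

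\begin{Lemma}\label{Lem:TM}
There are $\kappa$, registers $\alpha<\beta<\gamma$, a set of moves and a set of \emph{forbidden} ordered pairs of registers with the following property. For $m\geq j+2$, let $\omega^{j,m}$ be the array with $\alpha$ in position $2m-1$, with $\gamma$ in position $2j$, and with $\beta$ elsewhere.
\begin{enumerate}
\item[(a)] If $j\notin S$, then moves lead from $\omega^{j,m}$ to an array with a forbidden pair $(\omega_i,\omega_{i+1})$.
\item[(b)] Let $j\in S$ and let $m$ be large. Let $\Omega$ be the set of arrays obtained from $\omega^{j,m}$ by moves and by rotations through an even number of positions. Then no array in $\Omega$ has a forbidden pair, and $\omega^{j,m}$ is the smallest element of $\Omega$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take a deterministic Turing machine with squares $-1,0,1,\dots$. Initially the tape is blank apart from an end mark on square $-1$ and an input mark on square $2j$. The marks form a component of the tape symbols which no instruction alters. The head starts on square $-1$. Each instruction moves it by one square, but never left from the end mark. We choose the machine so that it halts if $j\in S$ and visits every square otherwise. The second property is achieved by keeping a step counter.

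By a letter we mean a tape symbol or a head letter, that is, a pair (state, tape symbol). A configuration is a sequence of letters indexed by $\Z/2m$ with exactly one head letter. The steps of the machine are transitions $(x,y)\to(x',y')$ on adjacent letters. Declare $(x,y)$ forbidden if $x$ is a head letter whose instruction moves right and $y$ is a tape symbol with the end mark. Delete the transitions starting from forbidden pairs.

If $j\notin S$, the run on the circular tape reaches a forbidden pair. If $j\in S$ and $m$ is large, it reaches a halting configuration. Every configuration has at most one successor, so a connected component of the transition graph contains at most one configuration without a successor. In the second case, the component of the initial configuration therefore contains no forbidden pair.

Now give a register one bit for each letter and two bits for each transition, called its left and right flag. A letter is represented by the register in which only its bit is set. The three lowest bits belong to the initial head letter $\alpha$, the blank $\beta$ and the blank with input mark $\gamma$. Replace each transition $(x,y)\to(x',y')$ by the following chain of eight moves, where the left flag is used in the left register and the right flag in the right register:
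\begin{enumerate}
\item set the flag in the register with the head, then set the other flag;
\item set the bits of $x'$ and $y'$, then clear those of $x$ and $y$;
\item clear the flag in the register now without the head, then clear the other flag.
\end{enumerate}
In the interior of a chain, each of the two registers is flagged or is a tape symbol. Any other adjacent pair then consists of two tape symbols, or has a flag on the wrong side, so it admits no move. The flags identify the transition, and the only possible moves are the two along the chain. No interior array has a forbidden pair. Hence the component of $\omega^{j,m}$ is a subdivision of the component considered before. This gives (a) and the first claim of (b).

No register occurring in $\Omega$ is zero. So an array $\omega\leq\omega^{j,m}$ in $\Omega$ has $\omega_{2m-1}=\alpha$. Having an unflagged head letter, it is a configuration, and its end mark is in position $2m-1$. Its input mark is then in position $2j$. Thus $\omega_{2j}\geq\gamma$ and all remaining registers are at least $\beta$, which forces $\omega=\omega^{j,m}$.
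\end{proof}

We call a function on the set of arrays \emph{admissible} if it is invariant under moves and vanishes on all arrays with a forbidden pair.

\section{Multilinear polynomials}\label{s:ML}

Let $k$ be a field. We refer to the elements of $\Z/n$ as \emph{sites} and to those of $\{0,1\}^{\Z/n}$ as \emph{words}. Consider multilinear polynomials
\[
Y=\sum_w c_wX^w,\qquad X^w=\prod_{l\in\Z/n}X_l^{w_l},\qquad c_w\in k.
\]
Let $P\in\Z[T]$ be monic and non-constant, and let $I=\{l,\dots,l+r-1\}$ be an interval of $r<n$ sites. Call two words $w,w'$ equivalent if they agree outside $I$ and
\[
P\ \Big|\ \sum_{i=0}^{r-1}(w_{l+i}-w'_{l+i})\,T^i .
\]
We say that $Y$ satisfies $C(P,r)$ if, for every interval $I$ of length $r$, the coefficients of $Y$ add up to zero on each equivalence class. These are the conditions that congruences will be able to express.

There is a useful reformulation. Let $\theta_{P,I}$ be the $k$-algebra homomorphism that fixes the variables outside $I$ and sends $X_{l+i}$ to the basis element $T^i$ of the group algebra of the additive group $\Z[T]/(P)$. This group is free abelian, so the target of $\theta_{P,I}$ is an integral domain. Condition $C(P,r)$ says that $\theta_{P,I}(Y)=0$ for all $I$ of length $r$. For $P=T^d-1$, the map $\theta_{P,I}$ just identifies those variables in $I$ whose distance along $I$ is divisible by $d$.

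Our aim is to find finitely many such conditions which describe admissible functions. We begin with the encoding of one bit. Put
\[
f_0=(X_1-X_3)(X_2-X_4),\qquad f_1=(X_1-X_2)(X_4-X_3).
\]

\begin{Lemma}\label{Lem:bit}
The multilinear polynomials in $X_1,\dots,X_4$ which vanish whenever three of the variables are identified are exactly the combinations $z_0f_0+z_1f_1$. Identifying $X_1$ with $X_2$, $X_3$ or $X_4$ turns such a combination into a fixed non-zero polynomial times $z_0$, $z_1$ or $z_0-z_1$, respectively.
\end{Lemma}

\begin{proof}
Identify all variables but $X_i$. As $i$ varies, this forces the terms of degree $0,1,3,4$ to vanish. For the coefficients $c_{ij}$ of $X_iX_j$ it gives
\[
c_{12}+c_{13}+c_{14}=0=c_{34}+c_{13}+c_{14}
\]
and the permuted relations. So $c_{12}=c_{34}$, $c_{13}=c_{24}$, $c_{14}=c_{23}$, and the space has dimension at most two. The remaining claims follow by substitution.
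\end{proof}

The next lemma will force a periodic frame on our words. We write the digits of a word on an interval from the highest site downwards. For $D\geq2$ let
\[
P_0=T^D-T^{D-1}-\dots-T-1.
\]

\begin{Lemma}\label{Lem:lock}
Two words are equivalent for $(P_0,I)$ if and only if they are connected by exchanges $01^D\leftrightarrow10^D$ inside $I$.
\end{Lemma}

\begin{proof}
An exchange preserves the class, and $01^D\to10^D$ lowers the number of ones. It thus suffices to show that distinct words $w,w'$ on $\{0,\dots,r-1\}$ which avoid $01^D$ are inequivalent. Let $\xi>1$ be the positive root of $P_0$. Equivalent words have the same value $\sum w_i\xi^i$.

A word on $\{0,\dots,l-1\}$ which avoids $1^D$ has value less than $\xi^l$. Indeed, it starts with $i<D$ ones and then ends or continues with a zero. By induction, its value is less than $\xi^{l-1}+\dots+\xi^{l-i-1}\leq\xi^l$. Now let $l$ be the highest site where $w,w'$ differ, say $w_l=1$ and $w'_l=0$. Then $w'$ avoids $1^D$ below $l$, so its value is smaller than that of $w$.
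\end{proof}

\subsection*{The conditions}

We group the registers in pairs. Each pair will occupy $e=8\kappa+2$ \emph{data sites}. In increasing order, these are $\kappa$ quadruples for the bits of the lower register, two \emph{middle sites}, and $\kappa$ quadruples for the bits of the upper register. Higher bits receive higher quadruples.

A forbidden pair or a move is described by a pattern in $\{0,1,*\}^{2\kappa}$, where $*$ marks the changing bit of a move. A \emph{test} is an equivalence relation on the $e$ data sites. We use the following tests.
\begin{enumerate}
\item[(i)] Identify the two middle sites.
\item[(ii)] Identify three sites of one quadruple. There is one test for each choice.
\item[(iii)] For each forbidden pair and each move, assign the first half of its pattern to the lower register and the second half to the upper register. In every quadruple, identify the first site with the second, third or fourth, according as the entry is $0$, $1$ or $*$.
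\item[(iv)] Proceed as in (iii) with the roles of the two registers exchanged, and also identify the two middle sites.
\end{enumerate}
For each test $\tau$, choose a map $\lambda_\tau$ from $\{1,\dots,e\}$ to itself whose non-empty fibres are the classes of $\tau$. Choose distinct primes $d_\tau>2e$. By the Chinese remainder theorem there are integers $1<l_1<\dots<l_e<h$ and $D>4(h+1)$ such that, with $L=h+D+1$,
\begin{equation}\label{eq:CRT}
l_\nu\equiv\lambda_\tau(\nu),\qquad L\equiv e\pmod{d_\tau}\qquad\text{for all }\nu,\tau.
\end{equation}
Note that $4L<5D$. Put
\[
E=\{1,\dots,h\}\setminus\{l_1,\dots,l_e\},\qquad P_1=\sum_{l\in E}T^{l-1}.
\]
The polynomial $P_1$ is monic of degree $h-1$ with constant term $1$. Our conditions are
\begin{equation}\label{eq:C}
\begin{gathered}
C(P_0,L+D),\qquad C(P_1,L+h),\\
C(T^{d_\tau}-1,L+h)\ \text{ for $\tau$ in (i)--(iii)},\qquad C(T^{d_\tau}-1,L)\ \text{ for $\tau$ in (iv)}.
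\end{gathered}
\end{equation}
All lengths occurring here are less than $2L$.

From now on let $n=mL$ with $m\geq5$. For $0\leq i<m$, the $i$th \emph{zone} consists of the sites $iL+1,\dots,iL+h$. Its data sites are the $iL+l_\nu$, and it carries the registers $\omega_{2i}$ and $\omega_{2i+1}$. The following $D+1$ sites, up to $(i+1)L$, form the $i$th \emph{lock}. By \eqref{eq:CRT}, two data sites in the same zone or in adjacent zones have distance divisible by $d_\tau$ exactly when they lie in the same zone and are identified by $\tau$. Define
\begin{gather*}
\pi_i=X_{(i+1)L}-\prod_{l=1}^DX_{(i+1)L-l},\qquad
\phi_i=\prod_{l\in E}X_{iL+l}-1,\\
\chi_i=X_{iL+l_{4\kappa+2}}-X_{iL+l_{4\kappa+1}},\qquad
\Pi=\prod_{i=0}^{m-1}\pi_i\phi_i\chi_i .
\end{gather*}
For an array $\omega$, let $f_\omega$ be the product over all quadruples of $f_0$ or $f_1$ in the variables of the quadruple, according to the corresponding bit of $\omega$. The $f_\omega$ are linearly independent.

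A site $l$ is a \emph{break} of a word $w$ if $w_l\neq w_{l-1}=\dots=w_{l-D}$. In other words, $l$ is the highest site of an occurrence of $01^D$ or $10^D$. Distinct breaks are at least $D$ apart. We call $w$ \emph{framed} if all multiples of $L$ are breaks. Since $L<2D$, a framed word has no further breaks. Let $Y^{\rm fr}$ denote the part of $Y$ supported on framed words.

\begin{Proposition}\label{Prop}
\begin{enumerate}
\item[(a)] If $z$ is an admissible function with values in $k$, then $\Pi\sum_\omega z(\omega)f_\omega$ satisfies \eqref{eq:C}.
\item[(b)] If $Y$ satisfies \eqref{eq:C}, then $Y^{\rm fr}=\Pi\sum_\omega z(\omega)f_\omega$ for an admissible function $z$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Consider the identifications given by a pattern on two adjacent registers. By Lemma \ref{Lem:bit}, they annihilate $\sum z(\omega)f_\omega$ exactly when $z$ vanishes on the forbidden pair, or is invariant under the move, in that position.

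(a) An interval of length $L+D$ contains a lock, so some $\pi_i$ is annihilated. An interval of length $L+h$ contains a zone. In the case of $P_1$ this annihilates $\phi_i$, for test (i) it annihilates $\chi_i$, and for tests (ii) and (iii) it annihilates $\sum z(\omega)f_\omega$.

Now take a test (iv) and an interval $I$ of length $L$. If $I$ contains both middle sites of a zone, then the corresponding $\chi_i$ is annihilated. Otherwise $I$ begins at a site $l$ with $iL+l_{4\kappa+1}<l\leq iL+l_{4\kappa+2}$ for some $i$. It then contains the registers $\omega_{2i+1}$ and $\omega_{2i+2}$, and $\sum z(\omega)f_\omega$ is annihilated.

(b) We first use $C(P_0,L+D)$. If a word has no break among some $L$ consecutive sites, then by Lemma \ref{Lem:lock} it is alone in its class for a suitable interval, so its coefficient is zero. Hence in a word occurring in $Y$, consecutive breaks are between $D$ and $L$ apart.

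Suppose such a word $w$ agrees with a framed word outside an interval of length at most $2L$. This interval meets at most three locks. So for some $i$, all multiples of $L$ not strictly between $iL$ and $(i+4)L$ are breaks of $w$. The breaks of $w$ divide this stretch into steps of length between $D$ and $L$. As $5D>4L$, there are exactly four steps, each of length $L$. Thus $w$ is framed. Consequently, if an equivalence class for one of the conditions \eqref{eq:C} contains a framed word, then all its members occurring in $Y$ are framed. This shows that $Y^{\rm fr}$ satisfies \eqref{eq:C} as well.

An interval of length $L+D$ contains exactly one complete lock. By Lemma \ref{Lem:lock}, the class of a framed word has two elements, which differ by the exchange in that lock. Their coefficients are opposite. Hence
\[
Y^{\rm fr}=Y_1\prod_i\pi_i,
\]
where $Y_1$ is multilinear in the variables of the zones.

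Let $I_i$ be an interval of length $L+h$ extending at most $D$ sites beyond the $i$th zone on either side. It meets no other zone and contains no complete lock. So $\theta_{P,I_i}$ annihilates none of the $\pi_{i'}$, whatever $P$ is. Since its target is a domain, it annihilates $Y_1$ for each condition $C(P,L+h)$ in \eqref{eq:C}.

For $P_1$, two distinct equivalent words on the zone differ exactly by changing all sites of $iL+E$ from $0$ to $1$ or back. Thus $\phi_i$ divides $Y_1$ for each $i$, and the quotient by $\prod\phi_i$ involves only data sites. No identification of variables annihilates $\pi_i$ or $\phi_i$, as these binomials are not homogeneous. So we may apply tests (i) and (ii) on the intervals $I_i$ to the quotient. Test (i) yields the factors $\chi_i$, and the tests (ii) together with Lemma \ref{Lem:bit} give
\[
Y^{\rm fr}=\Pi\sum_\omega z(\omega)f_\omega
\]
for some function $z$.

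The tests (iii) on $I_i$ do not annihilate $\Pi$, so they impose admissibility in position $(2i,2i+1)$. Finally, apply the tests (iv) on the interval of length $L$ beginning at $iL+l_{4\kappa+2}$. This interval contains only one middle site from each of two zones, so again $\Pi$ is not annihilated. The only registers it meets are $\omega_{2i+1}$ and $\omega_{2i+2}$, and on these the identifications are exactly those of the pattern. This gives admissibility in position $(2i+1,2i+2)$.
\end{proof}

\subsection*{The lowest word}

For an integer $b\geq2$, order the words by $[w]=\sum_{l=0}^{n-1}w_lb^l$. The order does not depend on $b$. The lowest monomials of $f_0$ and $f_1$ are $X_1X_2$ and $X_1X_3$. Hence the lowest word of $\Pi f_\omega$ is a strictly increasing function of $\omega$. Let $w^{j,m}$ be the lowest word of $\Pi f_{\omega^{j,m}}$, and let $\rho$ denote the rotation $(\rho w)_l=w_{l-1}$.

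\begin{Corollary}\label{Cor}
\begin{enumerate}
\item[(a)] If $j\in S$ and $m$ is large, then there is a $\rho$-invariant $Y$ over $k$ which satisfies \eqref{eq:C} and has lowest word $w^{j,m}$.
\item[(b)] If $m\geq j+5$ and some $Y$ satisfies \eqref{eq:C} and has lowest word $w^{j,m}$, then $j\in S$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(a) Take $\Omega$ from Lemma \ref{Lem:TM}(b). Its indicator function is admissible. So $Y_0=\Pi\sum_{\omega\in\Omega}f_\omega$ satisfies \eqref{eq:C}. It is invariant under $\rho^L$ and has lowest word $w^{j,m}$. Then $Y=\sum_{l=0}^{L-1}\rho^lY_0$ is $\rho$-invariant and satisfies \eqref{eq:C}. The summands have disjoint supports, because their breaks lie in different classes modulo $L$.

The lowest monomial of $\pi_{m-1}$ is $X_0$, so the $D$ highest digits of $w^{j,m}$ vanish. The same then holds for the lowest word $w$ of $Y$. Moreover $w_0=1$, since otherwise $\rho^{-1}w$ would be lower. Thus $0$ is a break of $w$. It follows that $w$ occurs in $Y_0$, and $w=w^{j,m}$.

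(b) The word $w^{j,m}$ is framed, so it is also the lowest word of $Y^{\rm fr}$. By Proposition \ref{Prop}(b), there is an admissible $z$ with $z(\omega^{j,m})\neq0$. Lemma \ref{Lem:TM}(a) now gives $j\in S$.
\end{proof}

\section{Two curves}\label{s:curves}

From here on, $k$ has characteristic $p$. The base of our fibration is the following twisted Fermat curve. Its points are found by the derivative argument of Mason and Stothers.

\begin{Lemma}\label{Lem:Fermat}
Let $B>3$ be a power of $p$. If $u,v\in k[t]$ satisfy
\[
t\,u^{B-1}+1=(t+1)\,v^{B-1},
\]
then $t\,u^{B-1}=t^{B^N}$ for some $N\geq0$.
\end{Lemma}

\begin{proof}
We may assume that $k$ is algebraically closed. Clearly $u\neq0$, so $tu^{B-1}=g^{p^i}$ for some $g\in k[t]$ with $g'\neq0$. Then $(t+1)v^{B-1}=(g+1)^{p^i}$. We have $g(0)=0$ and $g(-1)=-1$, and all other roots of $g(g+1)$ have multiplicity divisible by $B-1$. With $\delta=\deg g$, there are thus at most $2+2(\delta-1)/(B-1)$ distinct roots. Counting the zeros of $g'$ among them gives
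\[
2\delta-2-\frac{2(\delta-1)}{B-1}\leq\delta-1 .
\]
Hence $\delta=1$ and $g=t$. Finally $p^i\equiv1\pmod{B-1}$, so $p^i$ is a power of $B$.
\end{proof}

The fibres are curves of geometric genus zero, but their integral points have bounded degree.

\begin{Lemma}\label{Lem:fibre}
Let $b>2$ be a power of $p$ and $y\in k[t]$. The equation
\begin{equation}\label{eq:fibre}
y^b-y=(t^{b^n}-t)\,x^b
\end{equation}
has a solution $x\in k[t]$ if and only if $y=\sum_wc_wt^{[w]}$, where $w$ runs through $\{0,1\}^{\Z/n}$ and $c_{\rho w}=c_w^b$ for all $w$.
\end{Lemma}

\begin{proof}
With $x_0=y-t^{b^{n-1}}x$, equation \eqref{eq:fibre} becomes
\[
y=x_0+t^{b^{n-1}}x=x_0^b+t\,x^b .
\]
The two summands on the right have no monomial in common. For a non-zero solution, $\delta=\max(\deg x_0,\deg x)$ therefore satisfies $b\delta\leq b^{n-1}+\delta$, so $\delta<b^{n-1}$. Thus every exponent in $y$ has $n$ digits in base $b$, the highest being $0$ or $1$. The right-hand side arises from the middle expression by rotating these digits and raising the coefficients to the $b$th power. So the set of exponents is invariant under rotation, all digits are $0$ or $1$, and $c_{\rho w}=c_w^b$. For the converse, take for $x$ the quotient of $y$ on division by $t^{b^{n-1}}$.
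\end{proof}

We now fix $b$. The data in \eqref{eq:C} do not depend on it. So we can choose a power $b>3$ of $p$ so large that for each $C(P,r)$ in \eqref{eq:C} we have $P(b)>0$ and
\begin{equation}\label{eq:b}
P(b)\mid Q(b)\iff P\mid Q
\end{equation}
for all $Q\in\Z[T]$ of degree less than $r$ with coefficients in $\{0,\pm1\}$. Indeed, there are finitely many such $Q$, and their remainders modulo $P$ have smaller degree than $P$. Put $B=b^L$. Let $G\in\F_p[T]$ be the least common multiple of the polynomials
\[
T^{\,b^{2L-r}P(b)}-1,\qquad C(P,r)\text{ in \eqref{eq:C}}.
\]
Note that $G(0)\neq0$.

\begin{Lemma}\label{Lem:cong}
Let $s=t^{B^{m-2}}$, and let $y=\sum c_wt^{[w]}$ with $c_{\rho w}=c_w^b$. Then $G(s)$ divides $y$ in $k[t]$ if and only if $Y=\sum c_wX^w$ satisfies \eqref{eq:C}.
\end{Lemma}

\begin{proof}
Since $k[t]$ is free over $\F_p[s]$, we may treat each $C(P,r)$ separately. Put $\sigma=s^{b^{2L-r}}=t^{b^{n-r}}$. Split a word $w$ into its $r$ highest digits $w'$ and the rest $w''$, so that $t^{[w]}=\sigma^{[w']}t^{[w'']}$. The $t^{[w'']}$ belong to a basis of $k[t]$ over $k[\sigma]$. Hence $\sigma^{P(b)}-1$ divides $y$ exactly when, for each fixed $w''$, the coefficients add up to zero on each residue class of $[w']$ modulo $P(b)$. By \eqref{eq:b}, this is the requirement of $C(P,r)$ for the interval of the $r$ highest sites. Rotating a class raises its sum of coefficients to the $b$th power, so the requirement for one interval implies it for all.
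\end{proof}

\section{The equation}\label{s:eq}

It remains to prescribe the lowest word and to collect everything in one equation. For $m\geq j+5$ we have
\begin{equation}\label{eq:low}
[w^{j,m}]=1+c_1(1+B+\dots+B^{m-2})+c_2B^{m-1}+c_3B^j,
\end{equation}
with positive integers $c_1,c_2,c_3$ independent of $j$ and $m$. To see this, add the contributions of the factors of $\Pi f_{\omega^{j,m}}$. For $i\leq m-2$, the $i$th zone with registers $(\beta,\beta)$ and the $i$th lock together contribute $c_1B^i$. The last zone contributes $c_2B^{m-1}$, and the last lock contributes $1$. Replacing $\beta$ by the larger register $\gamma$ in position $2j$ adds $c_3B^j$.

Define polynomials in $t,a,U,W,Z$ by
\begin{gather*}
u=a^{B^3}U,\qquad s=t\,u^{B-1},\qquad M=s^{B^2}-t,\\
\mu=t\,(su)^{c_1}s^{Bc_2}a^{c_3},\qquad y=\mu\,G(s)\,(1+tZ),
\end{gather*}
and put
\[
F=(t+1)^b\,\bigl(MW^b-y^b+y\bigr)^{B-1}-(s+1)^b\,M^{B-1}.
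\]
Let $a=t^{B^j}$. If $u=t^{1+B+\dots+B^{m-3}}$, then \eqref{eq:low} gives
\begin{equation}\label{eq:val}
s=t^{B^{m-2}},\qquad M=t^{b^n}-t,\qquad \mu=t^{[w^{j,m}]}.
\end{equation}

Suppose first that $j\in S$. Choose $m$ large and set $N=1+B+\dots+B^{m-3}$. Take $U=t^{N-B^{j+3}}$, so that $u=t^N$ and \eqref{eq:val} holds. The polynomial $v=(t+1)^N$ satisfies $(t+1)v^{B-1}=s+1$. Let $Y=\sum c_wX^w$ be given by Corollary \ref{Cor}(a) over $\F_p$. Then $\sum c_wt^{[w]}$ has order $[w^{j,m}]$ at $t=0$, and it is divisible by $G(s)$ by Lemma \ref{Lem:cong}. After scaling $Y$ by an element of $\F_p^*$, this sum equals $y=\mu G(s)(1+tZ)$ for some $Z\in\F_p[t]$. Lemma \ref{Lem:fibre} provides $x\in\F_p[t]$ with $y^b-y=Mx^b$. For $W=x+v$ we obtain $MW^b-y^b+y=Mv^b$, and hence $F=0$. This solution lies in $\F_p[t]\subset R[t]$.

Conversely, let $U,W,Z\in R[t]$ be a solution, and let $k$ be the fraction field of $R$. We have $M\neq0$ because $t$ is not a $p$th power, and $s+1\neq0$ because $t$ divides $s$. The rational function $V=W^b-(y^b-y)/M$ satisfies
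\[
V^{B-1}=\Bigl(\frac{s+1}{t+1}\Bigr)^b .
\]
Thus $V=V^B/V^{B-1}$ is the $b$th power of some $v\in k(t)$, and $(t+1)v^{B-1}=s+1$. Since $B-1>1$, the function $v$ has no finite pole.

By Lemma \ref{Lem:Fermat}, $s=t^{B^{m-2}}$ for some $m\geq2$, and $u$ is a non-zero constant times $t^{1+B+\dots+B^{m-3}}$. From $B^{j+3}\leq\deg u<B^{m-2}$ we get $m>j+5$. So \eqref{eq:val} holds, up to a non-zero constant factor in $\mu$. Moreover
\[
y^b-y=(t^{b^n}-t)(W-v)^b .
\]
By Lemmas \ref{Lem:fibre} and \ref{Lem:cong}, $y=\sum c_wt^{[w]}$ for a multilinear polynomial $Y=\sum c_wX^w$ which satisfies \eqref{eq:C}. The order of $y$ at $t=0$ is that of $\mu$, so $Y$ has lowest word $w^{j,m}$. Corollary \ref{Cor}(b) shows that $j\in S$. This proves Theorem \ref{thm2}, and with it Theorem \ref{thm}. \qed

\begin{Remark}
Over $\F_q[t]$ there are finitely many polynomials of bounded degree. So if $S$ is not recursive, the degree of the smallest integral point on the soluble surfaces $F(t^{B^j},U,W,Z)=0$ admits no computable bound in terms of $j$. All these surfaces have bounded degree in $U,W,Z$.
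\end{Remark}

\begin{Remark}
The integrality of $Z$ is essential, since it carries all the congruences. The argument therefore says nothing about three unknowns over the field $\F_q(t)$. As it rests on the Frobenius map, it also leaves open the original question over $\N$ and $\Z$.
\end{Remark}

\end{document}
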